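\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{open}[thm]{Open question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathbb O}
\newcommand{\K}{\mathbb K}
\newcommand{\GG}{\mathbb G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\oB}{\overline B}
\newcommand{\hyp}{{}_2F_1}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Conformally invariant equations in Heisenberg groups]{Classification and Liouville type results for conformally invariant equations of arbitrary order in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

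\begin{abstract}
We prove that the positive finite energy solutions of the conformally invariant integral equation in the Heisenberg group are the standard bubbles, whatever the order of the equation. The same holds in the quaternionic and octonionic Heisenberg groups for a range of orders which contains the Yamabe equation. This settles the conjecture of Garofalo and Vassilev for all groups of Iwasawa type. We also obtain Liouville type results for subcritical equations of any order on the CR sphere. The proofs rest on a cooperative system and a sliding argument.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with the integral equation
\begin{equation}\label{main}
v(g)=\int_{\GG}\frac{v(h)^{(2Q-\lambda)/\lambda}}{|g^{-1}h|^{\lambda}}\,dh\quad\text{in }\GG,
\end{equation}
where $0<\lambda<Q$ and $\GG=\K^n\times\operatorname{Im}\K$ is the Heisenberg group over the complex numbers, the quaternions or the octonions. Thus $\K=\C$, $\HH$ or $\OO$ has real dimension $d=2$, $4$ or $8$, and $n\ge1$, with $n=1$ if $\K=\OO$. The group law and the gauge are
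$$(x,t)(x',t')=\Big(x+x',\,t+t'+2\operatorname{Im}\sum_jx_j\overline{x_j'}\Big),\qquad |(x,t)|=(|x|^4+|t|^2)^{1/4}.$$
The dilations are $\delta_r(x,t)=(rx,r^2t)$ and the homogeneous dimension is $Q=dn+2d-2$. These groups are the nonabelian groups of Iwasawa type.

When $\lambda=Q-2$, the kernel in~\eqref{main} is a multiple of the fundamental solution of the sub-Laplacian $\Delta_{\GG}$, see~\cite{Ka}. Up to a constant, one then finds the Yamabe equation
\begin{equation}\label{yamabe}
-\Delta_{\GG}v=v^{\frac{Q+2}{Q-2}}\quad\text{in }\GG.
\end{equation}
For $\K=\C$, the other values of $\lambda$ correspond to the CR invariant powers of the sub-Laplacian, of integer or fractional order $Q-\lambda$, see~\cite{BFM,FGMT,GG,Gr}. For every $\lambda$, equation~\eqref{main} is solved by the \emph{bubbles}
\begin{equation}\label{bubble}
v(g)=c\,r^{\lambda/2}\,\omega\big(\delta_r(g_0^{-1}g)\big)^{\lambda/4},\qquad\omega(x,t)=\frac1{(1+|x|^2)^2+|t|^2},
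\end{equation}
where $r>0$, $g_0\in\GG$ and $c=c(d,n,\lambda)>0$.

The basic question is whether there are other positive solutions. Jerison and Lee~\cite{JL} proved, by means of a remarkable differential identity, that~\eqref{yamabe} has no other positive solution of finite energy when $\K=\C$. Garofalo and Vassilev~\cite{GV} conjectured the same for all groups of Heisenberg type. For the groups considered here, their conjecture reads as follows.

\begin{conj}[Garofalo--Vassilev conjecture for groups of Iwasawa type]\label{conjGV}
Every positive solution $v\in L^{2Q/(Q-2)}(\GG)$ of~\eqref{yamabe} is a multiple of a bubble with $\lambda=Q-2$.
\end{conj}

It is proved in~\cite{GV} for solutions with a partial symmetry. Ivanov, Minchev and Vassilev~\cite{IMV1,IMV2} established it for $\K=\HH$, again through a differential identity. For $\K=\OO$ and without symmetry, only the minimizers seem to have been identified~\cite{CLZ2}.

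For general $\lambda$, Frank and Lieb~\cite{FL} showed that the bubbles give the extremals of the Hardy--Littlewood--Sobolev inequality when $\K=\C$. Christ, Liu and Zhang~\cite{CLZ1,CLZ2} extended this to $\K=\HH$, $\lambda\ge4$ and to $\K=\OO$, $\lambda\ge12$. These proofs use the sign of the second variation and do not apply to other critical points. They leave open the following counterpart of the Euclidean theorem of Chen, Li and Ou~\cite{CLO} and Li~\cite{Li}.

\begin{conj}[Analogue of the Jerison--Lee theorem for all orders]\label{conjFL}
If $\K=\C$ and $0<\lambda<Q$, then every positive solution $v\in L^{2Q/\lambda}(\GG)$ of~\eqref{main} is a bubble.
\end{conj}

Neither of the two classical methods is well suited to this problem. Differential identities are tied to local operators and become very involved as the order grows. In the simpler Riemannian setting, see~\cite{Ca,Ve} for order four and~\cite{LW} for order six. The method of moving planes uses an isometry $\iota$ which exchanges the two sides of a hypersurface and satisfies $|g^{-1}h|\le|g^{-1}\iota(h)|$ for $g,h$ on the same side. Taking $h$ on the hypersurface and $g=\iota(h)$ shows that $\iota$ must fix the hypersurface pointwise, and the Heisenberg group has no such isometry. A classification for $\K=\C$ by moving planes is nevertheless asserted in~\cite{PV}. We have not verified that argument, which has to get around this obstruction, and we make no use of it.

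Our first main result covers the three families of groups at once.

\begin{thm}\label{th1}
Let $2d-4<\lambda<Q$. If $v\in L^{2Q/\lambda}(\GG)$ is a nonnegative solution of~\eqref{main} which is not identically zero, then $v$ is one of the bubbles~\eqref{bubble}.
\end{thm}

No symmetry, minimality or bound on the Morse index is assumed. For $\K=\C$ the range is $0<\lambda<Q$, so that Conjecture~\ref{conjFL} holds. For $\K=\HH$ and $\K=\OO$ it is the interior of the range in which the extremals were found in~\cite{CLZ1,CLZ2}. It always contains $Q-2=dn+2d-4$, which gives the following consequence.

\begin{cor}\label{corGV}
Conjecture~\ref{conjGV} is true. In particular, it holds in the octonionic Heisenberg group.
\end{cor}

Our second main result is a Liouville type theorem on the CR sphere $S^{2n+1}\subset\C^{n+1}$. For $0<s<n+1$, let $\mathcal A_s$ be the CR invariant operator of order $2s$, normalized by $\mathcal A_s1=1$. Its inverse has a kernel proportional to $|1-\sum_j\zeta_j\overline{\eta_j}|^{-(n+1-s)}$, see~\cite{BFM}.

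\begin{thm}\label{th2}
Let $0<s<n+1$, $0\le\mu<1$ and $1<p\le p_*=\frac{n+1+s}{n+1-s}$, with $(\mu,p)\neq(0,p_*)$. Then every smooth positive solution of
$$\mathcal A_su-\mu\,u=u^p\quad\text{on }S^{2n+1}$$
is constant.
\end{thm}

For $s=1$, this is the spherical case of a conjecture of Wang~\cite{Wa}, proved by Ma, Ou and Wu~\cite{MOW}. For general $s$ and $\mu=0$, it was known for extremals~\cite{HW}. The pair $(0,p_*)$ has to be excluded because of the bubbles.

The sliding step of our proof parallels the work of Bonheure and Hamel~\cite{BH} on the fourth order Allen--Cahn equation. There, the unknown $u$ obeys no comparison principle by itself, but the pair formed by $u$ and an expression $c\,u-\Delta u$ does, and the sliding method~\cite{BN} is applied to both functions together. Their decomposition of the operator cannot be used as it stands, since the two second order factors of $\mathcal A_2$ already have complex coefficients~\cite{Gr}. We instead extend the solution from the sphere to a function $U$ in the unit ball, and we attach to $U$ a family of second order expressions. These satisfy a system with a positive kernel, which preserves two sign conditions when they are imposed together. The first one is a plurisubharmonicity condition. The second one has the form $t\,(U+\cdots)-c\,\Delta U\ge0$. We then decrease $t$, and rigidity follows at the critical position.

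\begin{open}
Does Theorem~\ref{th1} hold for $0<\lambda\le2d-4$ when $\K=\HH$ or $\OO$? Does it hold if $v$ is only locally in $L^{2Q/\lambda}$? Our proof gives neither, and it does not apply to groups of Heisenberg type which are not of Iwasawa type. For results without finite energy when $\K=\C$ and $\lambda=Q-2$, see~\cite{CLMR,FV}.
\end{open}

\noindent{\bf Outline.} Section~\ref{sec2} recalls the geometry of the ball and transfers the problem to the sphere. In Section~\ref{sec3} we derive the cooperative system, and we construct an extension which satisfies the sign conditions and an a priori bound. The sliding argument and the proofs of the main results are in Section~\ref{sec4}.

\section{A quick review of the ball model}\label{sec2}

We identify $\K^{n+1}$ with $\R^{2M}$, where $M=d(n+1)/2$, and we write $z\cdot w$ for the real scalar product. Let $B$ be the open unit ball, $S=\partial B$ and $\rho(z)=1-|z|^2$. Let $\sigma$ be the uniform probability measure on $S$, and let $\nu$ be the multiple of the Lebesgue measure for which
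$$\int_Bh\,d\nu=\int_0^1\!\!\int_Sh(\sqrt\tau\,\eta)\,\tau^{M-1}\,d\sigma(\eta)\,d\tau.$$

A \emph{line} is a subspace $z\K$, $z\ne0$, if $\K=\C$ or $\HH$. In $\OO^2$, the lines are $\{0\}\times\OO$ and the subspaces $\{(x,mx):x\in\OO\}$, $m\in\OO$. Lines have real dimension $d$, and each $z\neq0$ lies on exactly one line $L(z)$. Let $\Pi_L$ be the orthogonal projection on $L$, and set
$$\Phi(z,w)=|z|^2\,|\Pi_{L(z)}w|^2,\qquad\Psi(z,w)=1-2\,z\cdot w+\Phi(z,w).$$
Explicitly, $\Phi(z,w)=|\sum_j\overline{z_j}w_j|^2$ if $\K=\C$ or $\HH$, whereas
$$\Phi(z,w)=|z_1|^2|w_1|^2+|z_2|^2|w_2|^2+2\,(z_2\overline{z_1})\cdot(w_2\overline{w_1})\quad\text{if }\K=\OO.$$
In all cases $\Phi$ is a \emph{symmetric} polynomial, quadratic in each variable. Hence the entries of $|z|^2\Pi_{L(z)}$ are polynomials. The symmetry also shows that $w\perp L$ implies $L(w)\perp L$, so that every line is part of an orthogonal decomposition of $\K^{n+1}$ into lines. We write $\Psi_\xi=\Psi(\cdot,\xi)$. For $\xi\ne0$,
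\begin{equation}\label{psi}
\Psi_\xi(z)=|\xi|^2\,\big|\Pi_{L(\xi)}z-\xi/|\xi|^2\big|^2.
\end{equation}
Thus $\Psi$ is nonnegative and convex in each variable, and $0<\Psi\le4$ on $\oB\times B$.

The ball $B$ is a model of the hyperbolic space over $\K$, in which $\Psi(z,w)/(\rho(z)\rho(w))$ is the squared hyperbolic cosine of the distance. We use two classical facts, see~\cite[\S19]{Mo} and~\cite{CDKR}.
\begin{itemize}
\item[(I1)] The compact Lie group of the orthogonal maps which preserve $\Psi$ is transitive on~$S$.
\item[(I2)] The hyperbolic isometries are transitive on $B$. They preserve the function $\chi(z,w)=\rho(z)\rho(w)/\Psi(z,w)$ and the measure $\rho^{-Q/2-1}d\nu$.
\end{itemize}

From now on $2d-4<\lambda<Q$. For $\gamma\in\R$ we write $\gamma'=\gamma+1-d/2$, and we set
$$a=\frac\lambda4,\qquad b=\frac Q2-a,\qquad s=b-a,\qquad p_*=\frac ba,\qquad c_0=\frac{\Gamma(b)\Gamma(b')}{\Gamma(M)\Gamma(s)}.$$
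Then
\begin{equation}\label{param}
0<a'<b',\qquad a+b'=a'+b=M,\qquad M-a-a'=s>0.
\end{equation}
We shall need the classical formula for the spherical functions,
\begin{equation}\label{mean}
\int_S\Psi(z,\eta)^{-\gamma}d\sigma(\eta)=\hyp(\gamma,\gamma';M;|z|^2)=\sum_{j\ge0}\frac{(\gamma)_j(\gamma')_j}{(M)_j\,j!}|z|^{2j}\qquad(z\in B,\ \gamma'>0),
\end{equation}
which is checked in Remark~\ref{remH} below, and Gauss' formula
\begin{equation}\label{gauss}
\hyp(\alpha,\beta;c;1)=\frac{\Gamma(c)\Gamma(c-\alpha-\beta)}{\Gamma(c-\alpha)\Gamma(c-\beta)}\qquad(\alpha,\beta>0,\ c>\alpha+\beta).
\end{equation}

For a function $h$ on $S$, define
$$Gh(z)=c_0\int_S\Psi(z,\eta)^{-a}h(\eta)\,d\sigma(\eta),\qquad z\in\oB.$$
For $\zeta\in S$, formula~\eqref{psi} gives $\sigma(\{\Psi_\zeta<r^4\})\le Cr^Q$. Hence $\Psi_\zeta^{-a}\in L^r(S)$ for $r<Q/\lambda$, and the Hardy--Littlewood--Sobolev inequality holds~\cite{FS}: $G$ is bounded from $L^r(S)$ to $L^q(S)$ if $1<r<q<\infty$ and $1/r-1/q=1-\lambda/Q$. Moreover, for $0\le r\le1$ and $\zeta,\eta\in S$,
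$$\Psi(r\zeta,\eta)=|\zeta-r\Pi_{L(\zeta)}\eta|^2\ge\Psi(\zeta,\eta)/4.$$
Dominated convergence and~\eqref{param}--\eqref{gauss} then yield
\begin{equation}\label{radial}
\lim_{r\to1^-}Gh(r\zeta)=Gh(\zeta)\ \text{ for bounded }h,\qquad G1=1\ \text{ on }S.
\end{equation}

Finally, the Cayley transform $\mathcal C$ maps $\GG$ onto $S$ minus a point and satisfies
$$\Psi(\mathcal Cg,\mathcal Ch)=C_1\,\omega(g)\,\omega(h)\,|g^{-1}h|^4,\qquad\mathcal C^*\sigma=C_2\,\omega^{Q/2}dg$$
with positive constants $C_1,C_2$, see~\cite{CLZ1,CLZ2,FL}. Write $v=c\,\omega^a\,u\circ\mathcal C$. For a suitable constant $c$, a function $v\in L^{2Q/\lambda}(\GG)$ solves~\eqref{main} if and only if $u\in L^{p_*+1}(S)$ solves $u=G(u^{p_*})$ on $S$. Translations and dilations of $\GG$ extend to a transitive group of isometries of $B$, and the bubbles~\eqref{bubble} correspond to the powers of the Poisson kernel
\begin{equation}\label{bubbleS}
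u=\rho(\xi)^a\,\Psi_\xi^{-a},\qquad\xi\in B.
\end{equation}

\section{A cooperative system and a priori bounds}\label{sec3}

In this section we allow a more general right-hand side and study
\begin{equation}\label{eqS}
u=G\big(f(u)\big)\ \text{ on }S,\qquad u\in L^{p_*+1}(S),\quad u\ge0,\quad u\not\equiv0.
\end{equation}
We assume either that
\begin{equation}\label{crit}
f(u)=u^{p_*},
\end{equation}
or that
\begin{equation}\label{sub}
\K=\C\quad\text{and}\quad f(u)=\sum_{i=1}^m\mu_iu^{p_i},\quad\text{with }\mu_i>0,\ \ 1\le p_i\le p_*,\ \ p_1<p_*.
\end{equation}
Our aim is Proposition~\ref{propext}, which extends $u$ to the ball. We start with regularity. The first half of the proof is the usual lifting argument, as in~\cite{CLO,Li}.

\begin{lem}\label{lemreg}
Every solution of~\eqref{eqS} is positive and smooth on $S$.
\end{lem}

\begin{proof}
Fix $q>p_*+1$. For $\ell\ge1$, let $V=f(u)/u$ on $\{u>\ell\}$ and $V=0$ elsewhere. Then $u-G(Vu)$ is bounded. Since $V\le Cu^{p_*-1}$, the norm of $V$ in $L^{Q/(Q-\lambda)}$ tends to $0$ as $\ell\to\infty$. For large $\ell$, the map $h\mapsto G(Vh)$ is therefore a strict contraction of both $L^{p_*+1}$ and $L^q$, whence $u\in L^q$. As $q$ is arbitrary, H\"older's inequality shows that $u$ is bounded.

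Let $G_\epsilon$ have the smooth kernel $c_0(\Psi+\epsilon)^{-a}$. By~(I1), $G_\epsilon1$ is constant on $S$, and the norm of $G-G_\epsilon$ on $L^\infty(S)$ is $1-G_\epsilon1$, which tends to $0$ with $\epsilon$. Thus $u$ is continuous, and it is positive by~\eqref{eqS}. For small $\epsilon$, the map $\mathcal N(h)=h-(G-G_\epsilon)f(h)$ is a smooth local diffeomorphism of $C(S)$ near $u$. For $R$ in the group of~(I1), we have $\mathcal N(u\circ R)=(G_\epsilon f(u))\circ R$, which depends smoothly on $R$. Hence $R\mapsto u\circ R$ is smooth near the identity, and $u$ is smooth by transitivity.
\end{proof}

We now introduce the second order expressions which accompany the unknown. For a line $L$, let $\Delta_LU=\operatorname{tr}(\Pi_L\nabla^2U)$. For $\gamma'>0$ and $y\in\K^{n+1}$, we define, with $x=z-y$,
\begin{equation}\label{defH}
H^\gamma_yU(z)=U(z)+\frac{x\cdot\nabla U(z)}\gamma+\frac{|x|^2\Delta_{L(x)}U(z)}{4\gamma\gamma'},\qquad H^\gamma_\infty U=\frac{\Delta U}{4\gamma\gamma'}.
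\end{equation}
The coefficients of these operators are polynomials in $(z,y)$.

\begin{lem}\label{lemH}
Wherever $\Psi_\xi>0$, one has
$$H^\gamma_y\Psi_\xi^{-\gamma}=\Psi(y,\xi)\,\Psi_\xi^{-\gamma-1}\quad\text{and}\quad H^\gamma_\infty\Psi_\xi^{-\gamma}=|\xi|^2\,\Psi_\xi^{-\gamma-1}.$$
\end{lem}

\begin{proof}
We may assume $\xi\neq0$. Let $\Pi=\Pi_{L(\xi)}$, $e=\Pi z-\xi/|\xi|^2$ and $U=|e|^{-2\gamma}$. Then
$$\nabla U=-2\gamma|e|^{-2\gamma-2}e,\qquad\nabla^2U=|e|^{-2\gamma-2}\Big(4\gamma(\gamma+1)\frac{e\otimes e}{|e|^2}-2\gamma\,\Pi\Big).$$
The trace gives $H^\gamma_\infty U=|e|^{-2\gamma-2}$. By the symmetry of $\Phi$, every unit vector $w\in L(\xi)$ satisfies $|x|^2|\Pi_{L(x)}w|^2=|\Pi x|^2$. Hence $|x|^2\Delta_{L(x)}U=4\gamma\gamma'|e|^{-2\gamma-2}|\Pi x|^2$ and
$$H^\gamma_yU=|e|^{-2\gamma-2}\,|e-\Pi x|^2=|e|^{-2\gamma-2}\,\big|\Pi y-\xi/|\xi|^2\big|^2.$$
The conclusion follows from~\eqref{psi}.
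\end{proof}

\begin{rem}\label{remH}
The left-hand side of~\eqref{mean} is radial and analytic, and it is annihilated by $H_0^\gamma-H_\infty^\gamma$ by Lemma~\ref{lemH}. Since $\gamma\gamma'H_0^\gamma|z|^{2j}=(j+\gamma)(j+\gamma')|z|^{2j}$ and $\gamma\gamma'H^\gamma_\infty|z|^{2j}=j(j+M-1)|z|^{2j-2}$, this proves~\eqref{mean}.

When $\K$ is associative, $H_y^\gamma U$ is a multiple of the Laplacian of the homogeneous function $|z_0|^{-2\gamma}U(zz_0^{-1})$ in the direction $(1,y)\K$. For $\K=\C$, the operator $H_0^\gamma-H_\infty^\gamma$ is then a multiple of the ambient Laplacian used in~\cite{GG} to construct the CR invariant operators. This is the origin of~\eqref{defH}.
\end{rem}

The next lemma is a variant of M.~Riesz' uniqueness theorem for potentials~\cite{Ri}.

\begin{lem}\label{lemdense}
The functions $\Psi_\xi^{-b}$, $\xi\in B$, span a dense subspace of $C^2(\oB)$.
\end{lem}

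\begin{proof}
Let $T$ be a continuous linear form on $C^2(\oB)$ which vanishes on these functions. We view $T$ as a compactly supported distribution. Fix a line $L$. By~\eqref{psi}, $T$ vanishes on $z\mapsto|x-\Pi_Lz|^{-2b}$ for all $x\in L$ with $|x|>1$. In $L$ one has $\Delta|x|^{-2\gamma}=4\gamma\gamma'|x|^{-2\gamma-2}$. Differentiating in $x$, we see that $T$ vanishes on $|x-\Pi_Lz|^{-2b-2j}$ for all integers $j\ge0$. By polynomial approximation in the variable $|x-\Pi_Lz|^{-2}$, it vanishes on $\exp(-|x-\Pi_Lz|^2)$. By analyticity, this holds for all $x\in L$. The image of $T$ under $\Pi_L$ thus has zero convolution with a Gaussian, so that $\widehat T=0$ on $L$. The lines cover $\K^{n+1}$, and smooth functions are dense in $C^2(\oB)$. Hence $T=0$.
\end{proof}

For $z\in\oB$ and $w\in B$, consider the positive kernel
$$K(z,w)=\sum_{i\ge0}k_i\,\frac{\rho(z)^i\rho(w)^i}{\Psi(z,w)^{a+1+i}},\qquad k_i=\frac{(a+1)_i(a'+1)_i}{i!\,(i+1)!},$$
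which is symmetric on $B\times B$. For $z\in B$ we set
\begin{align*}
\cE F(z)&=G(F|_S)(z)+c_0\,aa'\rho(z)\int_BK(z,w)F(w)\,d\nu(w),\\
\cK h(z)&=c_0\,bb'\int_BK(z,w)h(w)\,\rho(w)\,d\nu(w).
\end{align*}
We also fix $q>2M$, so that $W^{2,q}(B)\subset C^1(\oB)$. The following lemma is the key step. It says that $\cE$ extends $G$, and that it acts on all the expressions~\eqref{defH} through the same positive operator $\cK$.

\begin{lem}\label{lemkey}
\begin{enumerate}
\item[(i)] For all $\xi\in B$, $\ \cE\Psi_\xi^{-b}=\rho(\xi)^{-s}\Psi_\xi^{-a}$ and $\cK\Psi_\xi^{-b-1}=\rho(\xi)^{-s}\Psi_\xi^{-a-1}$.
\item[(ii)] $\cE$ is a positive operator of norm one on $C(\oB)$, and $\cE F=G(F|_S)$ on $S$.
\item[(iii)] For all $F\in W^{2,q}(B)$ and $y\in\K^{n+1}\cup\{\infty\}$, in the sense of distributions in $B$,
\begin{equation}\label{system}
H_y^a(\cE F)=\cK(H_y^bF).
\end{equation}
\item[(iv)] There are $c>0$ and, for each $\epsilon>0$, a constant $C_\epsilon$ such that every bounded $h\ge0$ satisfies
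\begin{equation}\label{smp}
c\int_Bh\rho\,d\nu\le\cK h\le\epsilon\|h\|_\infty+C_\epsilon\int_Bh\rho\,d\nu\quad\text{in }B.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: reduction of~\emph{(i)} to $z=0$.} Let $k(\tau)=\sum_ik_i\tau^i$, so that $K=\Psi^{-a-1}k(\chi)$, and let $d\pi=\rho^{-a-b-1}d\nu$ be the invariant measure. Multiply the first identity by $\rho(z)^a\rho(\xi)^b$ and the second one by $\rho(z)^{a+1}\rho(\xi)^{b+1}$. The right-hand sides become $\chi(z,\xi)^a$ and $\chi(z,\xi)^{a+1}$. Up to their constant factors, the two integrals over $B$ become
$$\int_B\chi(z,w)^{a+1}k(\chi(z,w))\,\chi(w,\xi)^{\beta}\,d\pi(w),\qquad\beta=b\ \text{ and }\ \beta=b+1.$$
Since $\epsilon\rho^{\epsilon-1}d\nu$ converges weakly to $\sigma$ as $\epsilon\to0^+$, the integral over $S$ becomes
$$\lim_{\epsilon\to0^+}\epsilon\int_B\chi(z,w)^{a+\epsilon}\chi(w,\xi)^b\,d\pi(w).$$
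By~(I2), none of these quantities changes when an isometry is applied to both $z$ and $\xi$. We may thus assume that $z=0$.

\emph{Step 2: proof of~\emph{(i)}.} We have $K(0,w)=k(\rho(w))$. Termwise integration, together with~\eqref{param} and~\eqref{gauss}, gives for all integers $j\ge0$
$$1+aa'\int_0^1k(1-\tau)\,\tau^{M+j-1}d\tau=\hyp(a,a';M+j;1)=\frac{(M)_j(s)_j}{c_0\,(b)_j(b')_j}$$
and
\begin{equation}\label{moment}
\begin{aligned}
\int_0^1k(1-\tau)(1-\tau)\,\tau^{M+j-1}d\tau&=\frac{\hyp(a+1,a'+1;M+j+2;1)}{(M+j)(M+j+1)}\\
&=\frac{(M)_j(s)_j}{c_0\,bb'\,(b+1)_j(b'+1)_j}.
\end{aligned}
\end{equation}
By~\eqref{mean}, the mean of $\Psi_\xi^{-\gamma}$ on the sphere $\{|w|^2=\tau\}$ is $\hyp(\gamma,\gamma';M;\tau|\xi|^2)$. Taking $\gamma=b$ and $\gamma=b+1$, we obtain
$$\cE\Psi_\xi^{-b}(0)=\cK\Psi_\xi^{-b-1}(0)=\sum_{j\ge0}\frac{(s)_j}{j!}|\xi|^{2j}=\rho(\xi)^{-s}.$$
All terms are nonnegative, which justifies the exchanges of sums and integrals.

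\emph{Step 3: proof of~\emph{(ii)} and~\emph{(iii)}.} The choice $\xi=0$ gives $\cE1=\cK1=1$. Thus $|\cE F|\le\|F\|_\infty$. By~(i) and Lemma~\ref{lemdense}, $\cE F$ extends continuously to $\oB$ for every $F\in C(\oB)$. Furthermore $|\cE F-G(F|_S)|\le(1-G1)\|F\|_\infty$ in $B$, so that~(ii) follows from~\eqref{radial}.

For $F=\Psi_\xi^{-b}$, the identity~\eqref{system} follows from~(i) and Lemma~\ref{lemH}. These functions span a dense subspace of $W^{2,q}(B)$. Since $K$ is symmetric and $\cK1=1$, the operator $\cK$ has norm one on $L^1(\rho\,d\nu)$. Both sides of~\eqref{system} are therefore continuous from $W^{2,q}(B)$ to the space of distributions, and~(iii) follows.

\emph{Step 4: proof of~\emph{(iv)}.} The lower bound holds because $K\ge4^{-a-1}$. For the upper bound, we first note that the equality $c_0bb'\int_BK(z,\cdot)\rho\,d\nu=1$ also holds for $z\in S$. Indeed, in that case $K(z,\cdot)=\Psi_z^{-a-1}$, and by~\eqref{mean} the integral is
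$$\int_0^1\hyp(a+1,a'+1;M;\tau)(1-\tau)\,\tau^{M-1}d\tau=\frac{\hyp(a+1,a'+1;M+2;1)}{M(M+1)},$$
which is~\eqref{moment} with $j=0$. Now the kernels
$$K_j(z,w)=\sum_{i\le j}k_i\,\rho(z)^i\rho(w)^i\,\big(\Psi(z,w)+1/j\big)^{-a-1-i}$$
are continuous on $\oB\times\oB$ and increase to $K$. By Dini's theorem, there is $j$ such that $c_0bb'\int_B(K-K_j)(z,\cdot)\rho\,d\nu\le\epsilon$ for all $z\in\oB$. We take $C_\epsilon=c_0bb'\max K_j$.
\end{proof}

We say that $U$ is \emph{$\gamma$-admissible} if $U\in W^{2,q}(B)$, $U>0$ in $\oB$ and, almost everywhere in~$B$,
\begin{equation}\label{adm}
H_y^\gamma U\ge0\ \text{ for all }y\in\K^{n+1},\qquad\text{and}\qquad H_0^\gamma U-H_\infty^\gamma U\ge0.
\end{equation}
It is enough to test countably many $y$. These conditions are linear in $U$, which makes them suitable for~\eqref{system}. To see how they behave under $f$, we write $U=e^{2\gamma\phi}$ and set
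$$\Sigma_L\phi=\Delta_L\phi+(d-2)|\Pi_L\nabla\phi|^2,\qquad\Sigma\phi=\Delta\phi+(d-2)|\nabla\phi|^2.$$
Since $\gamma/\gamma'=1+(d-2)/(2\gamma')$, the chain rule gives, with $x=z-y$,
\begin{equation}\label{split}
\frac{H_y^\gamma e^{2\gamma\phi}}{e^{2\gamma\phi}}=\Psi(x,-\nabla\phi)+\frac{|x|^2\,\Sigma_{L(x)}\phi}{2\gamma'},\qquad\frac{H_\infty^\gamma e^{2\gamma\phi}}{e^{2\gamma\phi}}=|\nabla\phi|^2+\frac{\Sigma\phi}{2\gamma'}.
\end{equation}
At a given point, the first condition in~\eqref{adm} is equivalent to
\begin{equation}\label{psh}
\Sigma_L\phi\ge0\quad\text{for every line }L.
\end{equation}
Indeed, \eqref{psh} is sufficient because $\Psi\ge0$. Conversely, let $e=\Pi_L\nabla\phi$. If $e\ne0$, take $x=-e/|e|^2$, for which $\Psi(x,-\nabla\phi)=0$. If $e=0$, let $|x|\to\infty$ in $L$.

Condition~\eqref{psh} does not depend on $\gamma$. It means that $\phi$ is plurisubharmonic if $d=2$, and that $e^{(d-2)\phi}$ is plurisubharmonic in the sense of Alesker~\cite{A1,A2} if $d=4$ or $8$. Summing over an orthogonal decomposition into lines, we see that it implies $\Sigma\phi\ge\Sigma_L\phi\ge0$. It therefore implies $H^\gamma_\infty U\ge0$ and
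\begin{equation}\label{theta}
\Theta_t:=\Sigma\phi-t|z|^2\,\Sigma_{L(z)}\phi\ \ge\ \rho\,\Sigma\phi\ \ge\ 0\qquad\text{for }0\le t\le1.
\end{equation}

\begin{lem}\label{lemf}
Let $U=e^{2a\phi}$ be $a$-admissible and let $F=f(U)$. Then $F$ is $b$-admissible and
\begin{equation}\label{upper}
H_0^bF\le F\,\big(1+H_0^aU/U\big).
\end{equation}
Moreover, for $t\in[0,1]$, set
\begin{equation}\label{WZ}
W_t=tH_0^aU-H_\infty^aU,\qquad Z_t=tH_0^bF-H_\infty^bF.
\end{equation}
If $W_t\ge0$ almost everywhere, then, almost everywhere,
\begin{equation}\label{gain}
Z_t\ge\frac s{2a'b'}\,\rho\,F\,\Sigma\phi\ \text{ under~\eqref{crit}},\qquad Z_t\ge t\mu_1\Big(1-\frac{p_1}{p_*}\Big)U^{p_1}\ \text{ under~\eqref{sub}}.
\end{equation}
\end{lem}

\begin{proof}
By~\eqref{split},
\begin{equation}\label{Wt}
\frac{W_t}U=t\,\Psi(z,-\nabla\phi)-|\nabla\phi|^2-\frac{\Theta_t}{2a'}.
\end{equation}

Assume~\eqref{crit}. Then $F=e^{2b\phi}$, so the first condition in~\eqref{adm} holds by~\eqref{psh}. Since $b'>a'$, the bound~\eqref{upper} follows from~\eqref{split}. Formula~\eqref{Wt} holds for $Z_t/F$ with $b'$ in place of $a'$, whence
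$$\frac{Z_t}F=\frac{W_t}U+\frac s{2a'b'}\,\Theta_t.$$
With~\eqref{theta}, this gives~\eqref{gain}.

Assume now~\eqref{sub}. Then $\gamma'=\gamma$ and $\Sigma_L=\Delta_L$ is linear. By linearity it is enough to treat one term $F=U^p=e^{2b\kappa\phi}$, where $1\le p\le p_*$ and $\kappa=p/p_*$. The function $\kappa\phi$ satisfies~\eqref{psh}. By convexity, $\Psi(z,-\kappa\nabla\phi)\le1-\kappa+\kappa\Psi(z,-\nabla\phi)$, and~\eqref{upper} follows from~\eqref{split}. Next, $W_1\ge0$ gives $\Psi(z,-\nabla\phi)\ge|\nabla\phi|^2\ge\Phi(z,\nabla\phi)$, whence $1+2z\cdot\nabla\phi\ge0$. Therefore
$$\Psi(z,-\kappa\nabla\phi)-\kappa^2\,\Psi(z,-\nabla\phi)=(1-\kappa)\big(1+\kappa(1+2z\cdot\nabla\phi)\big)\ge1-\kappa.$$
Since $\kappa/b=\kappa^2/(pa)\le\kappa^2/a$, we conclude that
$$\frac{Z_t}F=t\,\Psi(z,-\kappa\nabla\phi)-\kappa^2|\nabla\phi|^2-\frac{\kappa\,\Theta_t}{2b}\ge\kappa^2\,\frac{W_t}U+t(1-\kappa).$$
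Summing over the terms of $f$ gives~\eqref{gain}.

In both cases, \eqref{gain} with $t=1$ gives the second condition in~\eqref{adm} for $F$.
\end{proof}

We also need one admissible function with prescribed boundary values.

\begin{lem}\label{lemstart}
Every positive $h\in C^2(S)$ is the trace of a $b$-admissible function $F\in C^2(\oB)$.
\end{lem}

\begin{proof}
Extend $h$ to a positive $C^2$ function on $\K^{n+1}$. Let $\mathcal V$ be the set of all $\psi\in C^2(\oB)$ with $\|\psi-h\|_{C^2(\oB)}\le\frac12\min_{\oB}h$. All estimates below are uniform in $\psi\in\mathcal V$. Write
$$\Box=4bb'(H_0^b-H_\infty^b)=|z|^2\Delta_{L(z)}-\Delta+4b'z\cdot\nabla+4bb'.$$
For $\beta>0$, a direct computation gives
\begin{align*}
\rho^{\beta+1}\,\Box\rho^{-\beta}&=\big(2\beta d+8b'\beta-4\beta(\beta+1)\big)|z|^2-4\beta M+4bb'\rho\\
&=4\beta(s-\beta)+O(\rho).
\end{align*}
Take $\beta=s/2$. Since $(|z|^2\Pi_{L(z)}-I)z=-\rho z$, the cross term in the Leibniz formula is $O(\rho^{-\beta})$, so that
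$$\Box(\rho^{-\beta}\psi)=\rho^{-\beta-1}\big(s^2\psi+O(\rho)\big).$$
Moreover $\nabla^2\log(\rho^{-\beta}\psi)\ge(s/\rho-C)I$, which gives~\eqref{psh} near $S$. Hence there is $r_0<1$ such that $\rho^{-\beta}\psi$ satisfies~\eqref{adm}, with $\gamma=b$, for $r_0\le|z|<1$.

Let $P=1+\epsilon|z|^2$, so that $H_y^bP=P+2\epsilon\,x\cdot z/b+\epsilon d|x|^2/(2bb')$. For small $\epsilon>0$, there is $c>0$ such that $H_y^bP\ge c(1+|x|^2)$ and $\Box P\ge c$ in $\oB$, for all $y$. On $\{|z|\le r_0\}$ we have $|H_y^b(\rho^{-\beta}\psi)|\le C(1+|x|^2)$ and $|\Box(\rho^{-\beta}\psi)|\le C$. We can thus fix $A>0$ such that $F_\psi=\rho^{-\beta}\psi+AP$ satisfies~\eqref{adm} in all of $B$, for every $\psi\in\mathcal V$.

For $r<1$ close to $1$, the function $\psi=h(\cdot/r)-A(1+\epsilon r^2)(1-r^2)^\beta$ belongs to $\mathcal V$. Set $F(z)=(1-r^2)^\beta F_\psi(rz)$. Then $F\in C^2(\oB)$ is positive and $F=h$ on $S$. The dilation preserves~\eqref{adm}, because $H_y^b[F_\psi(r\,\cdot)]=(H_{ry}^bF_\psi)(r\,\cdot)$, $H_\infty^b[F_\psi(r\,\cdot)]=r^2(H_\infty^bF_\psi)(r\,\cdot)$ and $H_\infty^bF_\psi\ge0$.
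\end{proof}

We can now construct the extension. As in the work of Brascamp and Lieb on log-concavity~\cite{BL}, the sign conditions are obtained by working in a class which is preserved by both the linear and the nonlinear operation.

\begin{prop}\label{propext}
If $u$ solves~\eqref{eqS}, then there is an $a$-admissible function $U$ such that
$$U=\cE\big(f(U)\big)\ \text{ in }\oB,\qquad U=u\ \text{ on }S,\qquad H_0^aU\in L^\infty(B).$$
\end{prop}

\begin{proof}
\emph{Step 1: a compact convex set.} By Lemma~\ref{lemreg}, $u$ is smooth and positive. Let $m_0=c_04^{-a}\int_Sf(u)\,d\sigma>0$. For $\Lambda>0$, let $X_\Lambda$ be the set of $a$-admissible functions $U$ such that
$$U=u\ \text{ on }S,\qquad U\ge m_0\quad\text{and}\quad H_0^aU\le\Lambda\ \text{ in }B.$$
Every $U\in X_\Lambda$ satisfies $0\le\Delta U\le4aa'\Lambda$. Hence $U\le\max_Su$, and $X_\Lambda$ is bounded in $W^{2,q}(B)$ by elliptic estimates. This set is convex and closed in $W^{2,q}(B)$, hence weakly compact. It is therefore compact in $C(\oB)$.

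\emph{Step 2: the action of $\cE$.} Let $F$ be $b$-admissible, with $F=f(u)$ on $S$ and $H_0^bF$ bounded. We claim that
\begin{equation}\label{claim}
\cE F\in X_\Lambda\quad\text{as soon as}\quad\cK(H_0^bF)\le\Lambda.
\end{equation}
Indeed, $\cE F\in C(\oB)$, $\cE F\ge m_0$ and $\cE F=G(f(u))=u$ on $S$. Since $0\le H_\infty^bF\le H_0^bF$, the identity~\eqref{system} shows that $\Delta\cE F$ is bounded. By Weyl's lemma and the maximum principle, $\cE F$ coincides with the $W^{2,q}(B)$ solution of the corresponding Dirichlet problem. The inequalities~\eqref{adm} pass from $F$ to $\cE F$ by~\eqref{system} and the positivity of $\cK$. This proves~\eqref{claim}. In particular, by Lemma~\ref{lemstart}, $X_\Lambda$ is not empty for large $\Lambda$.

\emph{Step 3: the a priori bound.} Let $U\in X_\Lambda$. The constants below do not depend on $U$ or $\Lambda$. We integrate by parts twice. Since $\rho=0$ on $S$, no boundary term contains $\nabla U$, and $0<U\le\max_Su$ yields
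$$\int_B(H_0^aU)\,\rho\,d\nu\le C_1.$$
By Lemma~\ref{lemf}, $f(U)$ is $b$-admissible and $H_0^bf(U)\le C_2(1+H_0^aU)$. Then~\eqref{smp}, with $\epsilon=1/(2C_2)$, gives
$$\cK\big(H_0^bf(U)\big)\le C_2+\frac\Lambda2+C_1C_2C_\epsilon\le\Lambda$$
for large $\Lambda$. By~\eqref{claim}, the map $U\mapsto\cE(f(U))$ sends $X_\Lambda$ into itself. It is continuous for the uniform norm, and Schauder's theorem provides a fixed point.
\end{proof}

\section{Proof of the rigidity results}\label{sec4}

The main results are consequences of the following two theorems on equation~\eqref{eqS}.

\begin{thm}\label{th3}
Under~\eqref{crit}, the solutions of~\eqref{eqS} are exactly the functions~\eqref{bubbleS}.
\end{thm}

\begin{thm}\label{th4}
Under~\eqref{sub}, every solution of~\eqref{eqS} is constant.
\end{thm}

Let us first draw these consequences. Theorem~\ref{th1} follows from Theorem~\ref{th3} by the Cayley transform. For $\K=\C$ and $a=(n+1-s)/2$, one has $G=\mathcal A_s^{-1}$ on $S$, so that Theorem~\ref{th2} is Theorem~\ref{th4} with $f(u)=\mu u+u^p$.

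For Corollary~\ref{corGV}, let $r=2Q/(Q-2)$ and let $v\in L^r(\GG)$ be a positive solution of~\eqref{yamabe}. The convolution $w$ of $v^{r-1}$ with the fundamental solution of $-\Delta_\GG$ belongs to $L^r(\GG)$, by the Hardy--Littlewood--Sobolev inequality. The difference $v-w$ is $\Delta_\GG$-harmonic. The rescaled interior estimate $|v-w|\le CR^{-Q/r}\|v-w\|_{L^r}$ holds for all $R>0$, whence $v=w$. A multiple of $v$ thus solves~\eqref{main} with $\lambda=Q-2$, and Theorem~\ref{th1} applies.

We turn to Theorems~\ref{th3} and~\ref{th4}. Let $u$ solve~\eqref{eqS}, let $U=e^{2a\phi}$ be given by Proposition~\ref{propext}, and let $F=f(U)$. The functions $W_t$ and $Z_t$ of~\eqref{WZ} are bounded, by~\eqref{adm} and~\eqref{upper}. By~\eqref{system},
\begin{equation}\label{pair}
W_t=\cK Z_t.
\end{equation}
The pair $(W_t,Z_t)$ is thus cooperative: the nonnegativity of either function implies that of the other, by~\eqref{gain} and~\eqref{pair}. We slide both functions by decreasing $t$.

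\begin{lem}\label{lemslide}
There is $t^*\in[0,1]$ such that $W_{t^*}=Z_{t^*}=0$ almost everywhere in $B$.
\end{lem}

\begin{proof}
Since $U$ is admissible, $W_1\ge0$. We can therefore define
$$t^*=\inf\big\{t\in[0,1]:\ W_t\ge0\text{ almost everywhere in }B\big\}.$$
Then $W_{t^*}\ge0$, and $Z_{t^*}\ge0$ by~\eqref{gain}. Suppose that $Z_{t^*}$ is positive on a set of positive measure. By~\eqref{pair} and~\eqref{smp}, $W_{t^*}$ is bounded below by a positive constant. As $W_0=-H_\infty^aU\le0$, this forces $t^*>0$. But $H_0^aU$ is bounded, so that
$$W_t=W_{t^*}-(t^*-t)H_0^aU\ge0$$
for $t<t^*$ close to $t^*$, contrary to the definition of $t^*$. Hence $Z_{t^*}=0$, and $W_{t^*}=0$ by~\eqref{pair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
\emph{Step 1: the system becomes linear.} Lemma~\ref{lemslide} and~\eqref{gain} give $\Sigma\phi=0$ almost everywhere. As $0\le\Sigma_L\phi\le\Sigma\phi$, all the $\Sigma_L\phi$ vanish. For $y\in\K^{n+1}$, set
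$$h_y(z)=U(z)\,\Psi\big(z-y,-\nabla\phi(z)\big).$$
This function is nonnegative and continuous on $\oB$, because $\phi\in C^1(\oB)$. By~\eqref{split}, $H_y^aU=h_y$ and $H_y^bF=U^{p_*-1}h_y$. Hence, by~\eqref{system}, each $h_y$ solves the same linear equation
\begin{equation}\label{linear}
h=\cK\big(U^{p_*-1}h\big)\quad\text{almost everywhere in }B.
\end{equation}

\emph{Step 2: all the $h_y$ are proportional.} By~\eqref{smp}, a nonnegative solution $h\in C(\oB)$ of~\eqref{linear} either vanishes identically or is positive on $\oB$. Since $h_0(0)=U(0)>0$, the function $h_0$ is positive on $\oB$. Let $\theta(y)=\max_{\oB}h_y/h_0$. Then $\theta(y)h_0-h_y$ is a nonnegative solution of~\eqref{linear} with a zero in $\oB$, so it vanishes identically. Let $\xi=\nabla\phi(0)$. Evaluation at $z=0$ gives $\theta(y)=\Psi(-y,-\xi)=\Psi_\xi(y)$. We have proved that
\begin{equation}\label{final}
\Psi\big(z-y,-\nabla\phi(z)\big)=\Psi_\xi(y)\,\Psi\big(z,-\nabla\phi(z)\big)\quad\text{for all }z\in\oB,\ y\in\K^{n+1}.
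\end{equation}

\emph{Step 3: conclusion.} For $y=z$, \eqref{final} reads $\Psi_\xi(z)\,\Psi(z,-\nabla\phi(z))=1$. In particular $\Psi_\xi$ has no zero in $\oB$, and $|\xi|<1$ by~\eqref{psi}. The left-hand side of~\eqref{final} is $1+2(z-y)\cdot\nabla\phi(z)+O(|z-y|^2)$. Differentiating with respect to $y$ at $y=z$, we get
$$-2\nabla\phi=\frac{\nabla\Psi_\xi}{\Psi_\xi}\quad\text{in }\oB.$$
Therefore $U=C\,\Psi_\xi^{-a}$ for some $C>0$. Finally, by Lemma~\ref{lemkey}(i)--(ii), the function $C\,\Psi_\xi^{-a}$ solves~\eqref{eqS} if and only if $C^{p_*-1}=\rho(\xi)^s$, that is, $C=\rho(\xi)^a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th4}]
Under~\eqref{sub}, Lemma~\ref{lemslide} and~\eqref{gain} give $t^*=0$. Hence $H_\infty^aU=-W_0=0$. By~\eqref{split}, $H_\infty^aU\ge U|\nabla\phi|^2$. Thus $\phi$ is constant, and so is $u$.
\end{proof}

\end{document}
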